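\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amssymb}

\def\CC{{\mathbb C}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cN{{\mathcal N}}
\def\sH{{\mathsf H}}
\def\ra{\rightarrow}
\def\Sym{\mathop{\rm Sym}\nolimits}
\def\Hom{\mathop{\rm Hom}\nolimits}
\def\GL{\mathop{\rm GL}\nolimits}
\def\qed{{\hfill $\Box$}}

\newtheorem{theorem}{THEOREM}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large \bf On the Reconstruction of\\
\vspace{0.3cm}
Complete Intersections from Their\\
\vspace{0.4cm}
Infinitesimal Variations of Hodge Structure}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}
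{\small \sl \noindent
The Mather--Yau theorem recovers a smooth projective hypersurface from its
Jacobian ring, which is a graded Gorenstein algebra. Hodge theory sees only a
part of this ring, and the variational Torelli problem asks whether that part
suffices. We answer this question for complete intersections of any codimension
$c\ge2$ and large dimension. Namely, there is a constant $C=C(c)$ such that every
smooth complete intersection of dimension $n$ and degrees $d_1\le\dots\le d_c$,
with $d_c\ge7$ and $n\ge C\log d_c$, is determined by its infinitesimal variation
of Hodge structure. The generic Torelli theorem follows in the same range. In
each codimension this range contains all but finitely many families of
Calabi--Yau complete intersections, whose members are thus determined by a single
polynomial, the Yukawa coupling, or equivalently by the Gorenstein algebra it
defines.}
\end{quotation}

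\section{Introduction}\label{intro}

The subject of this paper is the recovery of a complex projective variety from a
finite-dimensional algebra attached to it. The model is the Mather--Yau theorem
\cite{MY}, according to which an isolated hypersurface singularity is determined
by its moduli algebra. For the cone over a smooth projective hypersurface this
algebra is the Jacobian ring, which is graded and Gorenstein. In \cite{FIKK},
\cite{I} the isomorphism problem for Gorenstein algebras was converted into the
affine equivalence problem for certain algebraic hypersurfaces $S_\pi$, and
$S_\pi$ was shown to be affine homogeneous for graded algebras. A projective
hypersurface is thereby encoded in the linear equivalence class of a polynomial
read off from a Gorenstein algebra.

One would like to have such a description in higher codimension, and in terms of
an algebra that is visible without knowing the equations of the variety. Hodge
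theory provides a candidate. For a smooth complete intersection $X$ of dimension
$n$, the first-order deformations of $X$ act by commuting operators on
$\bigoplus_{p+q=n}H^{p,q}_{\rm prim}(X)$. This action is the {\it infinitesimal
variation of Hodge structure} of $X$. If $X$ is Calabi--Yau, the operators
generate a graded Gorenstein algebra. The {\it variational Torelli problem} asks
whether the action determines $X$. A positive answer implies the {\it generic
Torelli theorem}: a very general $X$ is determined by its Hodge structure (see
\cite{CDT}). The difficulty is that the action involves only some graded pieces
of the Jacobian ring, and the linear forms are not among them.

For hypersurfaces, Donagi \cite{D} restored the linear forms by means of his
symmetrizer lemma, outside three infinite series. Two of the series were settled
by Cox and Green \cite{CG} and, recently, by Lin and Zhang \cite{LZ}. In the third
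one, which contains the Calabi--Yau hypersurfaces, Voisin treated quintic
threefolds \cite{V1} and proved the generic Torelli theorem in large degree by
using variations of higher order \cite{V2}. Less is known in higher codimension.
Green \cite{G} considered sufficiently ample divisors on a fixed variety.
Terasoma \cite{T} treated complete intersections of hypersurfaces of one and the
same degree, and Konno \cite{K} applied the symmetrizer method to further
classes, in both cases under numerical restrictions. That method exploits the
twist by the canonical bundle, so it produces no new graded pieces in the
Calabi--Yau case.

Our main result, Theorem \ref{main2}, solves the variational Torelli problem for
{\it every} smooth complete intersection of codimension $c\ge2$ whose largest
degree $d$ is at least $7$ and whose dimension is at least $C(c)\log d$. The
other degrees are arbitrary, and there is no condition on the canonical bundle.
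In each codimension the theorem covers all but finitely many Calabi--Yau
families, as well as all but finitely many Fano families with $d\ge7$. For some
types it overlaps with \cite{T}, \cite{K}. We know of no earlier result that
applies to arbitrary degrees, or to Calabi--Yau complete intersections of
codimension at least two and arbitrarily large dimension. For the latter
varieties we also obtain the exact analogue of the criterion of \cite{FIKK},
\cite{I} (see Corollary \ref{cor2}).

We deduce Theorem \ref{main2} from a statement of Mather--Yau type: $X$ is
determined by the quadratic relations among its first-order deformations (see
Theorem \ref{main1}). The idea is that in high dimension few of these relations
come from the Jacobian ideal, as compared with the number of products available.
Hence a long matrix with two rows, whose minors lie in the Jacobian ideal, must
have rank one on almost all of its columns. We prove this by counting sums of
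lattice points, and it enables us to find the linear forms. The valuation used
for the count is the one from the theory of Newton--Okounkov bodies \cite{KK},
\cite{LM}. The passage from products of subspaces to sumsets is familiar from
linear versions of Freiman's theorem (see, e.g. \cite{BCZ}). Once the linear
forms are known, we finish as in \cite{D}, \cite{MY}, \cite{GH}.

Definitions and precise statements occupy Section \ref{prelim}. The two theorems
are proved in Sections \ref{proofs1} and \ref{proofs2}, respectively.

\section{Statement of Results}\label{prelim}

Fix integers $c\ge2$, $n\ge6$ and $2\le d_1\le\dots\le d_c$, and set
$$
d:=d_c,\qquad N:=n+c+1,\qquad \kappa:=d_1+\dots+d_c-N.
$$
We always assume that $d\ge7$. Observe that
\begin{equation}
n+\kappa=\sum_{i=1}^c(d_i-1)-1\ge d-1.\label{nkappa}
\end{equation}
Let $V$ be a complex vector space with basis $x_1,\dots,x_N$, let $S:=\Sym V$,
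and let $f_i\in S_{d_i}$ be forms that define a smooth complete intersection
$X\subset\PP^{N-1}$. We say that $X$ has {\it type} $(n;d_1,\dots,d_c)$. Its
canonical bundle is $\cO_X(\kappa)$, so $X$ is Fano if $\kappa<0$ and
Calabi--Yau if $\kappa=0$. The ring $A:=S/(f_1,\dots,f_c)$ is Cohen--Macaulay of
dimension $n+1$, and it is factorial by the Grothendieck--Lefschetz theorem. The
numbers $a_m:=\dim A_m$ depend only on the type.

Consider the factorial ring $Q:=A[y_1,\dots,y_c]$, bigraded by $\deg x_j=(0,1)$
and $\deg y_i=(1,-d_i)$. Thus $Q_{1,m}=\bigoplus_i y_iA_{d_i+m}$. Let
$F:=\sum_i y_if_i\in S[y_1,\dots,y_c]$, and let $F_j\in Q_{1,-1}$ be the class
of $\partial F/\partial x_j$. Euler's identity gives
\begin{equation}
x_1F_1+\dots+x_NF_N=0\quad\hbox{in $Q$}.\label{euler}
\end{equation}
The {\it Jacobian ring} of $X$ is $R:=Q/J$, where $J:=(F_1,\dots,F_N)$. The
$S$-module $R_{1,*}$ is the Tjurina module of the cone over $X$, which plays the
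role of the moduli algebra for complete intersections. The data from which we
will reconstruct $X$ are
$$
T(X):=R_{1,0},\qquad K(X):=\ker\bigl(\Sym^2T(X)\ra R_{2,0}\bigr).
$$

Let $\Theta$ be the tangent bundle of $X$. The spaces
$\sH_{q,m}:=H^q(X,\Lambda^q\Theta(m))$ form a commutative bigraded ring $\sH$.
The next proposition collects the properties of $R$ that we need. They are of a
standard kind (cf. \cite{G}, \cite{T}, \cite{K}).

\begin{proposition}\label{basic}\sl
{\rm (i)} There is a natural ring homomorphism $R\ra\sH$, and it is bijective in
bidegrees $(q,m)$ with $q\in\{1,2,n-2\}$. In particular, $T(X)=H^1(X,\Theta)$.

{\rm (ii)} If $\sigma_1,\dots,\sigma_N\in Q_{2,0}$ and $\sum_j\sigma_jF_j=0$,
then there exists $g\in Q_{2,-1}$ such that $\sigma_j-x_jg\in J$ for all $j$.

{\rm (iii)} For $m\le1$ the number $\dim R_{1,m}$ depends only on the type of
$X$, and the Koszul sequence
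$$
0\ra R_{1,m-1}\ra\Hom(V,R_{1,m})\ra\Hom(\Lambda^2V,R_{1,m+1})
$$
is exact.
\end{proposition}

\noindent{\bf Proof:} By \cite[Satz 8.11]{Fl}, the group $H^j(X,\Omega^p_X(t))$
vanishes if $0<j<n$ and $j\ne p,n-p$, and also if $j=0$, $p<n$ and $t<p$. Since
$\Lambda^i\Theta\simeq\Omega_X^{n-i}(-\kappa)$, this and (\ref{nkappa}) yield
\begin{equation}
\begin{array}{ll}
H^j(X,\Lambda^i\Theta(m))=0&\hbox{if $0<j<n$ and $j\ne i,n-i$},\\[1mm]
H^0(X,\Theta(m))=0&\hbox{if $m\le3$}.
\end{array}\label{vanishing}
\end{equation}
Let $\cN:=\bigoplus_i\cO_X(d_i)$, and let $\widetilde\Theta$ be the kernel of the
surjection $V^*\otimes\cO_X(1)\ra\cN$ given by the Jacobian matrix. The Euler
field $E$ is a nowhere vanishing section of $\widetilde\Theta$ with quotient
$\Theta$. We have the exact sequences
\begin{gather}
0\ra\Lambda^{q-1}\Theta\stackrel{E\wedge}{\longrightarrow}
\Lambda^q\widetilde\Theta\ra\Lambda^q\Theta\ra0,\label{seq1}\\
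0\ra\Lambda^q\widetilde\Theta\ra\Lambda^qV^*\otimes\cO_X(q)\ra\dots\ra
V^*\otimes(\Sym^{q-1}\cN)(1)\ra\Sym^q\cN\ra0.\label{seq2}
\end{gather}
Twist the resolution of $\Lambda^q\widetilde\Theta$ in (\ref{seq2}) by $\cO_X(m)$
and take global sections. The result is the component of bidegree $(q,m)$ of the
Koszul complex of $F_1,\dots,F_N$ over $Q$. Its $i$th homology therefore maps to
$H^{q-i}(X,\Lambda^q\widetilde\Theta(m))$, compatibly with products. For $q<n$
this map is bijective, because the sheaves $\cO_X(t)$ have no cohomology in
degrees $1,\dots,n-1$.

Taking $i=0$ and projecting to $\Lambda^q\Theta$, we obtain the homomorphism
$R\ra\sH$. For $q\in\{1,2,n-2\}$ the $q$th and $(q+1)$th cohomology groups of
$\Lambda^{q-1}\Theta(m)$ vanish by (\ref{vanishing}), so (i) follows from
(\ref{seq1}). Next, $H^2(X,\Lambda^3\Theta(-1))=0$. Hence, by (\ref{seq1}) and
(i), the first Koszul homology in bidegree $(3,-1)$ consists of multiples of the
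cycle $E=(x_1,\dots,x_N)$. Koszul boundaries have entries in $J$, and (ii)
follows.

To obtain (iii), set $M:=(V^*\otimes A(1))/AE$ and consider the exact sequence of
graded $S$-modules
$$
0\ra L\ra M\ra Q_{1,*}\ra R_{1,*}\ra0 .
$$
Here $L_m=H^0(X,\Theta(m))$ vanishes for $m\le3$, which gives the statement about
dimensions. The modules $M$ and $Q_{1,*}$ have depth at least $n$. Consequently,
for $i=0,1$ the $i$th cohomology of the Koszul complex
$\Hom(\Lambda^\bullet V,R_{1,m-1+\bullet})$ embeds into the $(i+2)$th cohomology
of $\Hom(\Lambda^\bullet V,L_{m-1+\bullet})$. The latter is zero, since
$L_{m+1+i}=0$ for $m\le1$.\qed
\vspace{0.2cm}

We can now formulate the algebraic theorem on which everything else rests.

\begin{theorem}\label{main1}\sl For every $c\ge2$ there is a constant $C(c)$ with
the following property. Let $X$, $X'$ be smooth complete intersections of type
$(n;d_1,\dots,d_c)$, where
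\begin{equation}
d_c\ge7\qquad\hbox{and}\qquad n\ge C(c)\log d_c.\label{range}
\end{equation}
If there is a linear isomorphism $\varphi:T(X')\ra T(X)$ whose symmetric square
maps $K(X')$ into $K(X)$, then $X$ and $X'$ are projectively equivalent.
\end{theorem}

We say that $X$ and $X'$ have {\it isomorphic infinitesimal variations of Hodge
structure} if there are linear isomorphisms $T(X')\ra T(X)$ and
$H^{p,q}_{\rm prim}(X')\ra H^{p,q}_{\rm prim}(X)$, $p+q=n$, compatible with the
cup products
$$
T(X)\times H^{p,q}_{\rm prim}(X)\ra H^{p-1,q+1}_{\rm prim}(X).
$$
No compatibility with polarizations is required. Our second theorem is the
variational Torelli theorem.

\begin{theorem}\label{main2}\sl Two smooth complete intersections of the same
type satisfying {\rm (\ref{range})} are projectively equivalent if and only if
they have isomorphic infinitesimal variations of Hodge structure.
\end{theorem}

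\begin{corollary}\label{cor1}\sl Let $X$ be a very general complete intersection
of a type satisfying {\rm (\ref{range})}, and $X'$ any smooth complete
intersection of that type. If the Hodge structures $H^n(X,\QQ)_{\rm prim}$ and
$H^n(X',\QQ)_{\rm prim}$ are isomorphic, then $X$ and $X'$ are projectively
equivalent.
\end{corollary}

If $\kappa\le0$, then $d\le n+1$ by (\ref{nkappa}). Thus, for fixed $c$,
condition (\ref{range}) excludes only finitely many Fano and Calabi--Yau types
with $d\ge7$. If $\kappa=0$, then $d\ge N/c$, and so it excludes only finitely
many Calabi--Yau types altogether.

For $\kappa=0$ the {\it Yukawa coupling} of $X$ is the form
$\phi\mapsto\phi^n\in\sH_{n,0}\simeq\CC$ on $T(X)$. Let $B(X)$ be the graded
Gorenstein algebra having this form as its Macaulay inverse system. With $B(X)$
and a projection $\pi$ of its maximal ideal ${\mathfrak m}$ onto the socle, paper
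\cite{I} associates the hypersurface
$S_\pi=\{u\in{\mathfrak m}:\pi(\exp(2u)-1)=0\}$.

\begin{corollary}\label{cor2}\sl Fix $c\ge2$. For all but finitely many
Calabi--Yau types of codimension $c$, the following conditions on two smooth
complete intersections $X$, $X'$ of that type are equivalent:

{\rm (a)} $X$ and $X'$ are projectively equivalent;

{\rm (b)} their Yukawa couplings are linearly equivalent;

{\rm (c)} the algebras $B(X)$ and $B(X')$ are isomorphic;

{\rm (d)} the hypersurfaces $S_\pi$ of $B(X)$ and $B(X')$ are linearly
equivalent.
\end{corollary}

\begin{remark}\rm The proof uses (\ref{range}) only through the explicit
inequality (\ref{key}) below and the bound $n\ge6$. The constant $C(c)$ is
effective, but it is very large, and we have not tried to optimize it. We obtain
nothing in low dimension, for instance for Calabi--Yau threefolds, and nothing
for types with $d\le6$.
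\end{remark}

\section{Proof of Theorem \ref{main1}}\label{proofs1}

The proof consists of three steps. First, we show that a matrix with two rows
and few independent minors has rank one on almost all columns (Proposition
\ref{rankone}). Next, we use this fact twice in order to identify the linear
forms on $X$ and $X'$ (Propositions \ref{annihilator} and \ref{linear}). Finally,
we recover the Tjurina module in non-positive degrees, and with it the equations.

We begin with the numerical input. Set $k:=n-1$ and $b_m:=\binom{k+m}{k}$. For
$\xi,\gamma\in\NN^k$ we write $|\xi|$ for the sum of the coordinates of $\xi$,
and $\xi\le\gamma$ for the coordinatewise order. Define
\begin{gather*}
D:=\max_{|\gamma|\le3d+1}\#\{\xi\in\NN^k:\xi\le\gamma,\ |\xi|\le d\},\\
\rho:=c\,(d+1)^{c+1}D,\qquad r:=9cN^3\rho,\qquad h:=\dim Q_{1,-1}.
\end{gather*}

\begin{lemma}\label{numerical}\sl There is a constant $C(c)$ such that
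{\rm (\ref{range})} implies $n\ge6$ and
\begin{equation}
b_d>3N^3r.\label{key}
\end{equation}
\end{lemma}

\noindent{\bf Proof:} We have to make $\varepsilon:=N^6(d+1)^{c+1}D/b_d$ smaller
than $1/(27c^2)$. Note that $n$ is large whenever $C(c)$ is large.

Suppose that $d\le k/32$. We have $D\le2^{3d+1}$ and $b_d\ge(k/d)^d$, hence
$$
D/b_d\le2\,(8d/k)^d\le2\,(8d/k)^7\,4^{7-d}.
$$
Since $(d+1)^{c+8}4^{-d}$ is bounded, $\varepsilon$ is at most a constant
depending on $c$ times $N^6/k^7$. This tends to zero as $n\ra\infty$.

Suppose now that $d>k/32$, and set $s:=d/(k+d)$. Then $s>1/33$ and
$s^{d/k}\ge e^{-1}$. If $|\gamma|\le3d+1$, at least half of the coordinates of
$\gamma$ do not exceed $7d/k$, and for them $s^{\gamma_i+1}\ge\eta:=e^{-7}/33$.
Giving each $\xi$ the weight $s^{|\xi|-d}$, we see that for some such $\gamma$
$$
D\le s^{-d}\prod_{i=1}^k\frac{1-s^{\gamma_i+1}}{1-s}
\le s^{-d}(1-s)^{-k}(1-\eta)^{k/2}.
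$$
Further, $b_d\,s^d(1-s)^k$ is the largest of the $k+d+1$ terms in the binomial
expansion of $(s+(1-s))^{k+d}$, so it is at least $1/(k+d+1)$. Therefore
$$
\varepsilon\le N^6(d+1)^{c+1}(k+d+1)(1-\eta)^{k/2}.
$$
As $d\le e^{n/C(c)}$, the right-hand side is as small as we wish if $C(c)$ is
large.\qed
\vspace{0.2cm}

From now on we assume (\ref{key}). The coordinate ring of a hyperplane section of
$X$ contains a polynomial ring in $k+1$ variables of degree one, so
$a_m\ge a_m-a_{m-1}\ge b_m$. Since $b_{m+1}\le Nb_m$, we obtain $a_{d-3}>3r$ and
$a_{d-1}-a_{d-2}>3N^2r$. Recalling that $h=\sum_ia_{d_i-1}$, we deduce
\begin{equation}
\begin{array}{l}
h>3N^2r,\\[1mm]
\dim Q_{1,-m}<h-3r\ \ \hbox{for $m\ge2$},\qquad
a_m<h-3r\ \ \hbox{for $m\le d-2$},\\[1mm]
a_{d-1}<h-3r\ \ \hbox{unless $d_{c-1}\le d-3$}.
\end{array}\label{sizes}
\end{equation}
Also, $\dim J_{2,0}\le N\dim Q_{1,1}\le cNa_{d+1}\le cN^3h$, whence
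\begin{equation}
2\rho\dim J_{2,0}<rh/4.\label{few}
\end{equation}

Next, we introduce a valuation (cf. \cite{KK}, \cite{LM}). Choose the basis of
$V$ so that the hyperplanes $x_1=0,\dots,x_k=0$ successively cut $X$ in smooth
irreducible complete intersections. The last of these is a curve
$Z\subset\PP^{c+1}$, on which we fix a point. Given a non-zero $g\in A_m$, divide
it by the highest possible power $x_1^{\xi_1}$ and reduce modulo $x_1$, then do
the same with $x_2$, and so on up to $x_k$. This produces a vector $\xi\in\NN^k$
and a non-zero section of $\cO_Z(m-|\xi|)$. Let $o$ be the order of this section
at the chosen point. For a non-zero bihomogeneous element
$P=\sum_\beta y^\beta g_\beta$ of $Q$ set
$$
\nu(P):=(\beta,\xi,o)\in\ZZ^c\times\ZZ^k\times\ZZ,
$$
where $\beta$ is the lexicographically smallest exponent with $g_\beta\ne0$, and
$\xi$, $o$ are attached to $g_\beta$. We order the values lexicographically and
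put $\nu(0):=\infty$. Then $\nu(PP')=\nu(P)+\nu(P')$, so $\nu$ extends to
quotients of bihomogeneous elements. For elements of equal bidegree one has
$\nu(P+P')\ge\min\{\nu(P),\nu(P')\}$. On a subspace of $Q_{q,m}$ of dimension $l$
the function $\nu$ takes exactly $l$ finite values.

\begin{lemma}\label{sums}\sl Let $m\le0$ and $m'\le1$. Every vector can be
written in at most $\rho$ ways as the sum of a finite value of $\nu$ on $Q_{1,m}$
and a finite value of $\nu$ on $Q_{2,m'}$.
\end{lemma}

\noindent{\bf Proof:} If there is such a representation, then the
$\ZZ^k$-component $\gamma$ of the vector satisfies $|\gamma|\le d+(2d+1)$. Let
$(\beta,\xi,o)$ be the first summand. There are $c$ possibilities for $\beta$,
and at most $D$ for $\xi$, since $\xi\le\gamma$ and $|\xi|\le d$. For given
$\beta$ and $\xi$, the number of possibilities for $o$ is at most
$h^0(Z,\cO_Z(d))\le\binom{c+1+d}{d}\le(d+1)^{c+1}$.\qed
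\vspace{0.2cm}

The following proposition is the heart of the proof.

\begin{proposition}\label{rankone}\sl Let $H$ be a vector space of finite
dimension at least $h/2$, and let $\lambda:H\ra Q_{1,m}$, $\mu:H\ra Q_{1,m'}$ be
linear maps, where $\lambda$ is injective, $m\le0$ and $m+m'\le1$. Suppose that
the minors
$$
[u,u']:=\lambda(u)\mu(u')-\lambda(u')\mu(u),\qquad u,u'\in H,
$$
span a space of dimension at most $2\dim J_{2,0}$. Then there is a quotient
$\tau$ of bihomogeneous elements of $Q$ such that $\mu=\tau\lambda$ on a subspace
of codimension less than $r$ in $H$.
\end{proposition}

\noindent{\bf Proof:} Fix a non-zero $u_0\in H$, and set
$$
\tau:=\frac{\mu(u_0)}{\lambda(u_0)},\qquad
\mu_0:=\mu-\tau\lambda=\frac{[u_0,\cdot\,]}{\lambda(u_0)}.
$$
The functions $\nu\circ\lambda$ and $\nu\circ\mu_0$ define two filtrations of
$H$. Choose a basis $u_1,\dots,u_l$ adapted to both. For each of the two
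functions, the value on a linear combination is then the minimum of the values on
the basis vectors that occur in it, and the finite values on basis vectors are
pairwise distinct.

Put $t_i:=\mu_0(u_i)/\lambda(u_i)$ and $g_i:=\nu(t_i)$. Call $i$ and $j$
equivalent if $t_i=t_j$ or $\nu(t_i-t_j)>g_i$. This is an equivalence relation,
$g_i$ is constant on each class, and the indices with $g_i=\infty$, if there are
any, form a single class. Arrange the classes in a sequence along which $g_i$
does not increase. If the class of $i$ precedes that of $j$, then
$\nu(t_j-t_i)=g_j<\infty$. Since $[u_i,u_j]=\lambda(u_i)\lambda(u_j)(t_j-t_i)$,
in this case we have
\begin{equation}
\nu([u_i,u_j])+\nu(\lambda(u_0))=\nu(\lambda(u_i))+\nu([u_0,u_j]).\label{sumset}
\end{equation}
The two summands on the right determine $i$ and $j$. Thus, by Lemma \ref{sums},
each value of the left-hand side comes from at most $\rho$ such pairs $(i,j)$.
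The left-hand side takes at most $2\dim J_{2,0}$ values.

Now cut the sequence of classes anywhere, and let $l_1$, $l_2$ be the numbers of
indices before and after the cut. By the above and (\ref{few}),
$l_1l_2<rh/4$. As one of $l_1$, $l_2$ is at least $h/4$, the other is less than
$r$. It follows that some class ${\mathcal C}$ has fewer than $r$ indices before
it and fewer than $r$ indices after it. In particular,
$\#{\mathcal C}>l-2r\ge r$. Let $g$ be the common value of $g_i$ for
$i\in{\mathcal C}$.

For all choices made, $g$ lies in a fixed finite set, because it is either
$\infty$ or of the form $\nu([u_0,u_i])-\nu(\lambda(u_0))-\nu(\lambda(u_i))$.
Make the choices so that $g$ is maximal. If $g=\infty$, then ${\mathcal C}$ is
the first class, $\mu_0$ vanishes on the span of the $u_i$ with
$i\in{\mathcal C}$, and we are done.

Suppose that $g<\infty$. Repeat the construction with $u_0$ replaced by one of
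the vectors $u_i$, $i\in{\mathcal C}$, and mark the new objects with a tilde. By
the definition of our equivalence,
$$
\nu(\tilde\mu_0(u_i))-\nu(\lambda(u_i))>g\quad\hbox{for all $i\in{\mathcal C}$}.
$$
The expansion of $u_i$ in the new basis contains a vector $\tilde u_j$ with
$\nu(\lambda(\tilde u_j))=\nu(\lambda(u_i))$, and for this vector
$\nu(\tilde\mu_0(\tilde u_j))\ge\nu(\tilde\mu_0(u_i))$. Hence $\tilde g_j>g$.
Distinct $i$ give distinct $j$, so there are at least $r$ indices with
$\tilde g_j>g$. They cannot all precede $\tilde{\mathcal C}$, and therefore
$\tilde g>g$. This contradicts the maximality of $g$.\qed
\vspace{0.2cm}

As a first application, we show that non-zero elements of $R_{1,1}$ cannot have
very large annihilators.

\begin{proposition}\label{annihilator}\sl Let $\delta\in Q_{1,1}$, and let
$H\subset Q_{1,-1}$ be a subspace of codimension at most $2r$. If
$\delta H\subset J$, then $\delta\in J$.
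\end{proposition}

\noindent{\bf Proof:} Choose linear maps $p_j:H\ra Q_{1,1}$ with
$\delta u=\sum_jp_j(u)F_j$, and set
$$
\mu_{ij}(u):=x_ip_j(u)-x_jp_i(u)\in Q_{1,2}.
$$
For $u,u'\in H$ the elements $\sigma_j:=up_j(u')-u'p_j(u)$ satisfy
$\sum_j\sigma_jF_j=0$. By Proposition \ref{basic}(ii),
$$
u\mu_{ij}(u')-u'\mu_{ij}(u)=x_i\sigma_j-x_j\sigma_i\in x_iJ_{2,0}+x_jJ_{2,0}.
$$
Thus Proposition \ref{rankone} applies to $\lambda(u):=u$ and $\mu:=\mu_{ij}$. We
obtain fractions $\tau_{ij}$ of bidegree $(0,3)$, and subspaces $H_{ij}$ of
codimension less than $r$ in $H$, such that $\mu_{ij}(u)=\tau_{ij}u$ on $H_{ij}$.

Let $P$ be the denominator of $\tau_{ij}$ in lowest terms. It divides every
element of $H_{ij}$, and $\dim H_{ij}>h-3r$. If $P$ has bidegree $(0,m)$, the
cofactors lie in $Q_{1,-1-m}$, so $m=0$ by (\ref{sizes}). If $P$ has bidegree
$(1,-m)$, then $m\le d$ and the cofactors lie in $A_{m-1}$. In this case
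(\ref{sizes}) forces $m=d$ and $d_{c-1}\le d-3$, so that $P$ is proportional to
$y_c$. Set $\zeta:=y_c$ if $d_{c-1}\le d-3$, and $\zeta:=1$ otherwise. We have
shown that $t_{ij}:=\zeta\tau_{ij}$ lies in $Q$ for all $i,j$.

Since $h>3N^2r$, any $N$ of the subspaces $H_{ij}$ have a non-zero vector in
common. Evaluating on such vectors the identities
$$
x_1\mu_{ij}=x_i\mu_{1j}-x_j\mu_{1i},\qquad \sum_j\mu_{1j}(u)F_j=x_1\delta u,
$$
the second of which follows from (\ref{euler}), we get
\begin{equation}
x_1t_{ij}=x_it_{1j}-x_jt_{1i},\qquad \sum_jt_{1j}F_j=x_1\zeta\delta.
\label{identities}
\end{equation}
The elements $x_1,x_2,x_3$ form a regular sequence in $Q$. The first identity in
(\ref{identities}) with $(i,j)=(2,3)$ therefore gives $t_{12}\equiv x_2t$ modulo
$x_1$ for some bihomogeneous $t$. Using it again with $i=2$, we find
$t_{1j}=x_jt+x_1\theta_j$ for all $j$, with bihomogeneous $\theta_j\in Q$. The
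second identity and (\ref{euler}) now yield $\zeta\delta=\sum_j\theta_jF_j$. If
$\zeta=1$, this is the claim. If $\zeta=y_c$, then
$\theta_j\in Q_{1,2-d}=y_cA_2$, and we cancel $y_c$.\qed
\vspace{0.2cm}

Now let $X'$ and $\varphi$ be as in Theorem \ref{main1}. We mark the objects
attached to $X'$ with a prime. The second application of Proposition
\ref{rankone} recovers the linear forms.

\begin{proposition}\label{linear}\sl There is a linear isomorphism
$\iota:V'\ra V$ such that
\begin{equation}
\iota(v)\,\varphi(wu)=\iota(w)\,\varphi(vu)\quad\hbox{in $R_{1,1}$}
\label{symmetric}
\end{equation}
for all $v,w\in V'$ and $u\in R'_{1,-1}$.
\end{proposition}

\noindent{\bf Proof:} Since $\dim Q'_{1,0}=\dim Q_{1,0}$, we can lift $\varphi$
to a linear isomorphism $\psi:Q'_{1,0}\ra Q_{1,0}$. Set $H:=Q'_{1,-1}$, so that
$\dim H=h$. For $v,w\in V'$ and $u,u'\in H$ we have $(vu')(wu)=(wu')(vu)$ in
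$Q'$. Hence the assumption on $\varphi$ implies
\begin{equation}
\psi(vu')\psi(wu)-\psi(wu')\psi(vu)\in J_{2,0}.\label{minors}
\end{equation}

Fix a non-zero $v_0\in V'$. For each $v\in V'$ apply Proposition \ref{rankone} to
$\lambda(u):=\psi(v_0u)$ and $\mu(u):=\psi(vu)$. We obtain a fraction $\tau(v)$
of bidegree $(0,0)$, and a subspace $H_v\subset H$ of codimension less than $r$,
such that
$$
\psi(vu)=\tau(v)\psi(v_0u)\quad\hbox{for $u\in H_v$}.
$$
Any three of the subspaces $H_v$ have a non-zero vector in common, so
$v\mapsto\tau(v)$ is a linear map. It is injective, because $\psi$ is injective
and $Q'$ is a domain. Moreover, $\tau(v_0)=1$.

Let $v\notin\CC v_0$, and write the non-constant fraction $\tau(v)$ in lowest
terms as $P_1/P_0$. The elements $P_0$, $P_1$ have the same bidegree, and $P_0$
divides every element of the space $\psi(v_0H_v)\subset Q_{1,0}$, whose dimension
exceeds $h-r$. If the bidegree is $(0,m)$, the cofactors lie in $Q_{1,-m}$, so
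$m=1$ by (\ref{sizes}). If it is $(1,-m)$, the cofactors lie in $A_m$, so $m$ is
$d-1$ or $d$. For $m=d-1$ we would have $d_{c-1}\le d-3$ and $Q_{1,1-d}=y_cV$,
which is impossible since $P_0$, $P_1$ are coprime. Thus $P_0$, $P_1$ lie either
in $V$ or in $Q_{1,-d}$, which consists of linear forms in $y_1,\dots,y_c$. In
both cases $P_0$ is irreducible.

The sum of two fractions with non-proportional irreducible denominators has a
reducible denominator. Therefore $P_0$ can be taken to be the same for all $v$.
The map $\iota(v):=\tau(v)P_0$ then embeds $V'$ into $V$ or into $Q_{1,-d}$.
Since $\dim Q_{1,-d}\le c<N$, it is an isomorphism onto $V$.

It remains to verify (\ref{symmetric}), for which we may assume that
$v\notin\CC v_0$. For $u'\in H_v\cap H_w$ the quotient $\chi(u'):=\psi(v_0u')/P_0$
lies in $Q_{1,-1}$, and
$$
\psi(vu')=\iota(v)\chi(u'),\qquad\psi(wu')=\iota(w)\chi(u').
$$
The map $\chi$ is injective, so its image has codimension at most $2r$ in
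$Q_{1,-1}$. Now take an arbitrary $u\in H$ and set
$\delta:=\iota(v)\psi(wu)-\iota(w)\psi(vu)$. By (\ref{minors}) we have
$\delta\chi(u')\in J$ for all $u'\in H_v\cap H_w$. Proposition \ref{annihilator}
gives $\delta\in J$, as required.\qed
\vspace{0.2cm}

\noindent{\bf Proof of Theorem \ref{main1}:} After a projective transformation of
$X'$ we may assume that $V'=V$ and that $\iota$ is the identity. Set
$\varphi_0:=\varphi$. We construct, by descending induction on $m\le0$, linear
maps $\varphi_{m-1}:R'_{1,m-1}\ra R_{1,m-1}$ such that
$$
\varphi_m(vu)=v\,\varphi_{m-1}(u),\qquad v\in V,\ u\in R'_{1,m-1}.
$$
We have $w\varphi_m(vu)=v\varphi_m(wu)$ for all $v,w\in V$. Indeed, for $m=0$
this is (\ref{symmetric}), and for $m<0$ both sides equal $\varphi_{m+1}(vwu)$.
Hence $\varphi_{m-1}(u)$ exists and is unique by Proposition \ref{basic}(iii).
The same proposition, applied to $X'$, shows that $\varphi_{m-1}$ is injective if
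$\varphi_m$ is. It is then bijective for reasons of dimension.

Let $G:=\bigoplus_iy_iS$ be the free graded $S$-module with $y_i$ in degree
$-d_i$. We have $R_{1,*}=G/{\mathfrak j}(F)$, where ${\mathfrak j}(F)\subset VG$
is generated by the elements $\partial F/\partial x_j$ and $y_if_l$, and
similarly for $X'$. Lifting the images of the generators $y_i$, we obtain a
graded endomorphism $g$ of $G$ that induces the maps $\varphi_m$, $m\le0$. By
Nakayama's lemma $g$ is an automorphism, and
$g({\mathfrak j}(F')_0)={\mathfrak j}(F)_0$.

The elements of $G_0$ are the tuples of forms of degrees $d_1,\dots,d_c$. Let
${\mathcal G}$ be the semidirect product of the group of graded automorphisms of
$G$ with $\GL(V)$, and ${\mathfrak g}$ its Lie algebra. This group acts linearly
on $G_0$, and tuples in one orbit define projectively equivalent schemes. The
tangent space ${\mathfrak g}F$ to the orbit of $F$ is precisely
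${\mathfrak j}(F)_0$. Therefore $F'':=gF'$ satisfies
${\mathfrak g}F''={\mathfrak g}F$.

Consider $F^{(t)}:=F+t(F''-F)$, $t\in\CC$. We have
${\mathfrak g}F^{(t)}\subset{\mathfrak g}F$, with equality outside a finite set
of values of $t$ that does not contain $0$ or $1$. Also
$F''-F\in{\mathfrak g}F$, since ${\mathfrak g}$ contains the scalars. Thus, with
finitely many points removed, the line $\{F^{(t)}\}$ is a connected curve that is
everywhere tangent to the orbits, and these orbits have constant dimension along
it. By Mather's lemma \cite[Lemma 3.1]{M} such a curve lies in a single orbit.
Hence $F'\in{\mathcal G}F$, and the theorem follows.\qed

\section{Proof of Theorem \ref{main2}}\label{proofs2}

We keep assumption (\ref{range}). It has to be shown that the space $K(X)$ is
visible in Hodge theory.

\begin{proposition}\label{hodge}\sl The kernel of the action of $\Sym^2T(X)$ on
$\bigoplus_{p+q=n}H^{p,q}_{\rm prim}(X)$ is $K(X)$. Moreover, if $\phi\in T(X)$
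and $\phi\cdot T(X)\subset K(X)$, then $\phi=0$. In particular, $T(X)$ acts
faithfully.
\end{proposition}

\noindent{\bf Proof:} The space $T(X)$ preserves primitive cohomology and kills
the powers of the hyperplane class. We may therefore work with the full spaces
$H^{n-q,q}(X)=\sH_{q,\kappa}$. On them $T(X)=\sH_{1,0}$ acts, up to sign, by
multiplication in $\sH$. By Proposition \ref{basic}(i), $K(X)$ is the kernel of
$\Sym^2T(X)\ra\sH_{2,0}$. So it suffices to check that every non-zero
$\omega\in\sH_{2,0}$ acts non-trivially on $\bigoplus_q\sH_{q,\kappa}$.

By Serre duality, the product
$$
\sH_{2,0}\times\sH_{n-2,2\kappa}\ra\sH_{n,2\kappa}\simeq\CC
$$
is a perfect pairing. By Proposition \ref{basic}(i), there is a monomial
$y^\beta x^\alpha$ of bidegree $(n-2,2\kappa)$ whose product with $\omega$ is
non-zero. It is enough to find a divisor of this monomial having bidegree
$(q,\kappa)$ for some $q$. Write $\|\beta\|:=\sum_i\beta_id_i$, so that
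$|\alpha|=\|\beta\|+2\kappa$. If $\kappa\ge0$, take a divisor of $x^\alpha$ of
degree $\kappa$. If $\kappa<0$, let $y^{\beta'}$ be a minimal divisor of
$y^\beta$ with $\|\beta'\|\ge-\kappa$. Then $0\le\|\beta'\|+\kappa<d$, whereas
(\ref{nkappa}) gives
$$
|\alpha|\ge2(n-2)+2\kappa\ge2d-6\ge d.
$$
Thus we can multiply $y^{\beta'}$ by a divisor of $x^\alpha$ of degree
$\|\beta'\|+\kappa$. This proves the first statement.

Suppose now that $\phi\cdot T(X)\subset K(X)$, and lift $\phi$ to
$\hat\phi\in Q_{1,0}$. Then $v\hat\phi\,Q_{1,-1}\subset J$ for every $v\in V$. By
Proposition \ref{annihilator} we have $v\phi=0$ in $R_{1,1}$, and Proposition
\ref{basic}(iii) yields $\phi=0$.\qed
\vspace{0.2cm}

\noindent{\bf Proof of Theorem \ref{main2}:} By Proposition \ref{hodge}, an
isomorphism of infinitesimal variations maps $K(X')$ onto $K(X)$, so Theorem
\ref{main1} applies. The converse is obvious.\qed
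\vspace{0.2cm}

\noindent{\bf Proof of Corollary \ref{cor1}:} The argument is the usual one (cf.
\cite{CDT}, \cite[Section 1.1]{V2}). Let $U\subset G_0$ be the open set of tuples
defining smooth complete intersections, and $\widetilde U$ its universal cover,
over which the local system of primitive cohomology is trivial. For every linear
automorphism $\Phi$ of its rational fibre, the pairs for which $\Phi$ is an
isomorphism of Hodge structures form an analytic subset of
$\widetilde U\times\widetilde U$. Decompose these countably many subsets into
countably many submanifolds on which the first projection has constant rank.
Remove from $U$ the images of those submanifolds on which the projection is not a
submersion. By \cite{CDK}, the removed set can be taken to lie in a countable
union of proper algebraic subvarieties.

Let $F$ be a remaining point, and let $F'\in U$ give an isomorphic Hodge
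structure. Then there is a holomorphic map $\sigma$ from a neighbourhood of $F$
to $U$, with $\sigma(F)=F'$, along which some $\Phi$ is an isomorphism of
variations of Hodge structure. For $\dot F\in G_0$, let $\phi\in T(X)$ and
$\phi'\in T(X')$ be the classes of $\dot F$ and $d\sigma(\dot F)$. By Griffiths'
formula for the derivative of the period map, $\Phi$ intertwines the actions of
$\phi$ and $\phi'$. Both actions are faithful by Proposition \ref{hodge}, so
$\phi\mapsto\phi'$ is a well-defined injective linear map. It is bijective by
Proposition \ref{basic}(iii), and Theorem \ref{main2} applies.\qed
\vspace{0.2cm}

\noindent{\bf Proof of Corollary \ref{cor2}:} As noted in Section \ref{prelim},
all but finitely many Calabi--Yau types satisfy (\ref{range}). The space
$Q_{n-2,0}$ is spanned by products of elements of $Q_{1,0}$, so $\sH_{n-2,0}$ is
spanned by products of elements of $T(X)$. By Serre duality, an element of
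$\Sym^2T(X)$ therefore annihilates the Yukawa coupling if and only if it lies in
$K(X)$. Together with Proposition \ref{hodge} this gives
$$
B(X)_1=T(X),\qquad K(X)=\ker\bigl(\Sym^2B(X)_1\ra B(X)_2\bigr).
$$

The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are clear. An isomorphism
$B(X')\ra B(X)$ induces one between the graded algebras associated with the
powers of the maximal ideals, and these are again $B(X')$ and $B(X)$. Hence (c)
implies (a) by Theorem \ref{main1}. Finally, by \cite[Proposition 2.1]{I} two
Gorenstein algebras are isomorphic if and only if their hypersurfaces $S_\pi$ are
affinely equivalent, and by \cite[Corollary 2.5]{I} these hypersurfaces are
affine homogeneous in the graded case. As they pass through the origin, (c) is
equivalent to (d).\qed

\end{document}
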